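\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\Image}{\mathop{\rm Im}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\begin{center}
{\bf \large On simple zeros of Dirichlet $L$-functions of large conductor\\ on the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf \S 1. Introduction and statement of the result}
\end{center}

The non-trivial zeros of a Dirichlet $L$-function are expected to lie on the critical line and to be simple. Selberg \cite{Sel} proved that the line contains a positive proportion of the zeros of $\zeta(s)$, and Karatsuba \cite{Kar} obtained this in intervals $[T,T+T^{27/82+\varepsilon}]$. Zhuravlev \cite{Zhu} applied Selberg's method to $L(s,\chi)$. For a character of growing conductor $q$, Motohashi \cite{Mot88} outlined a proof which is valid from height $T=q^{1/2+\varepsilon}$, in intervals of length $(qT)^{1/3+\varepsilon}$. These arguments detect zeros of odd order and do not distinguish a simple zero from a triple one.

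For simple zeros the known ranges are much narrower. Levinson's method \cite{Lev} counts simple zeros \cite{HB79}. It has been carried out for $\zeta(s)$ in intervals of length $T^{0.552}$ \cite{Ste}, and for $L(s,\chi)$ when $\log q=o(\log T)$ \cite{Wu}. In 2026 the pair correlation method was made unconditional, and for a fixed character more than two thirds of the zeros are now known to be simple and on the line \cite{AF} (see also \cite{Lam}, and \cite{Wang} for short intervals). On average over characters there are results for all conductors up to a bound \cite{CIS} and for a prime modulus \cite{HY}. To the best of our knowledge, every theorem giving a positive proportion of simple critical zeros of Dirichlet $L$-functions needs the size of the average, that is, the length of the interval times the number of characters, to exceed $(qT)^{1/2}$. In this paper the exponent $1/2$ is replaced by $1/3$.

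We first fix the notation. Let $\chi$ be a primitive character modulo $q\ge1$, and let $\chi(-1)=(-1)^{\mathfrak a}$ with $\mathfrak a\in\{0,1\}$. Then $L(s,\chi)=\mathcal X(s,\chi)L(1-s,\overline\chi)$, where
\begin{equation}\label{fe}
\mathcal X(s,\chi)=\epsilon_\chi\,2^s\pi^{s-1}q^{1/2-s}\,\Gamma(1-s)\sin\frac{\pi(s+\mathfrak a)}2,
\qquad |\epsilon_\chi|=1,\quad \epsilon_\chi\epsilon_{\overline\chi}=1 .
\end{equation}
Write $\mathcal X(\frac12+it,\chi)=e^{-2i\vartheta(t)}$ with $\vartheta$ real-analytic. The function $Z(t)=e^{i\vartheta(t)}L(\frac12+it,\chi)$ is real for real $t$. Denote by $N^*(T_1,T_2;\chi)$ the number of simple zeros $\frac12+it$ of $L(s,\chi)$ with $T_1<t\le T_2$. If $d^2\mid q$, then $\chi\psi$ is primitive modulo $q$ for every character $\psi$ modulo $d$.

\begin{theorem}\label{th}
For every $\varepsilon>0$ there are $c(\varepsilon)>0$ and $Q_0(\varepsilon)$ with the following property. Let $\chi$ be a primitive character modulo $q$, let $d^2\mid q$, and suppose that
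\begin{equation}\label{range}
Q=qT\ge Q_0(\varepsilon),\qquad Q^{\varepsilon}\le H\le T,\qquad dH\ge Q^{1/3+\varepsilon}.
\end{equation}
Then
$$
\frac1{\varphi(d)}\sum_{\psi\bmod d}N^*(T,T+H;\chi\psi)\ge c(\varepsilon)H\log Q .
$$
\end{theorem}

Each $L(s,\chi\psi)$ has $O(H\log Q)$ zeros with ordinates in $(T,T+H]$, so the bound has the correct order. The principal case is $d=1$, where there is a single $L$-function. Applying the theorem to the interval $(T/2,T]$ we obtain

\begin{corollary}\label{c1}
Let $\chi$ be any primitive character modulo $q$. If $T\ge q^{1/2+\varepsilon}$ and $T\ge T_0(\varepsilon)$, then a proportion $\gg_\varepsilon1$ of the zeros of $L(s,\chi)$ with ordinates in $(0,T]$ are simple and lie on the critical line. In particular, $L(s,\chi)$ has a simple zero $\frac12+i\gamma$ with $0<\gamma\ll_\varepsilon q^{1/2+\varepsilon}$.
\end{corollary}

At the other extreme we obtain a statement about low zeros in a thin coset of characters, for example when $q=d^3$.

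\begin{corollary}\label{c2}
Let $d^2\mid q$ and $d\ge q^{1/3}$. If $T\ge q^\varepsilon$ and $T\ge T_0(\varepsilon)$, then a proportion $\gg_\varepsilon1$ of the zeros of the functions $L(s,\chi\psi)$, $\psi\bmod d$, with ordinates in $(0,T]$ are simple and lie on the critical line.
\end{corollary}

The constant $c(\varepsilon)$ is small, and we do not compute it.

\begin{center}
{\bf \S 2. Reduction to mean values. Auxiliary statements}
\end{center}

Atkinson \cite{Atk} detected zeros through negative values of $Z(t)Z(t+h)$. Baluyot \cite{Bal} combined this with a mollifier to reprove Selberg's theorem, using the fourth moment of $\zeta(s)$. We change this approach in two ways. First, a term involving derivatives is added to the product, and it cancels the effect of sign changes at multiple zeros. (Inequalities between a function and its derivatives were applied to $Z$, for the study of gaps, by Hall \cite{Hall}.) Second, the fourth moment of $L(s,\chi)$, which is not available under (\ref{range}), is replaced by that of a Dirichlet polynomial of length about $Q^{1/6}$.

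Put $\widehat g(\xi)=(2\pi)^{-1/2}\int g(y)e^{-i\xi y}dy$, $e(x)=e^{2\pi ix}$, $x^+=\max(x,0)$, and
$$
m(\xi)=\cos\frac{15\xi}4+\frac{11}5\,\xi^2\Bigl(\xi^2-\frac23\Bigr)^2 .
$$

\begin{lemma}\label{l1}
Let $g\in C_c^\infty(\bbR)$ be real. Suppose that whenever $a<b$ and $g(a)g(b)<0$, there is $c\in(a,b)$ with $g(c)=g'(c)=g''(c)=0$. Then
\begin{equation}\label{det}
\int_{\bbR}m(\xi)|\widehat g(\xi)|^2d\xi\ge0 .
\end{equation}
Moreover, $m<0$ on $[\frac12,1]$, and
\begin{equation}\label{num}
\int_0^1m^+(\xi)\,d\xi<0.292,\qquad \int_{2/3}^1|m(\xi)|\,d\xi>0.296 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell=15/4$, $\omega^2=2/3$ and $Dg=g'''+\omega^2g'$. Let $b=a+\ell$, suppose that $g(a)g(b)<0$, and take $c$ as in the statement. Variation of constants gives
$$
g(x)=\int_c^x\frac{1-\cos\omega(x-y)}{\omega^2}\,Dg(y)\,dy .
$$
The kernel lies between $0$ and $(x-y)^2/2$. By Cauchy's inequality,
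$$
g(a)^2\le\frac{(c-a)^5}{20}\int_a^c(Dg)^2,\qquad g(b)^2\le\frac{(b-c)^5}{20}\int_c^b(Dg)^2 .
$$
Since $(c-a)(b-c)\le(\ell/2)^2$, it follows that
$$
g(a)g(a+\ell)+\frac{(\ell/2)^5}{40}\int_a^{a+\ell}(Dg)^2\ge0 .
$$
This also holds when $g(a)g(a+\ell)\ge0$. Integrate over $a$ and apply Plancherel's formula. As $\ell^6/1280=2.172\ldots<11/5$, we get (\ref{det}).

On $[0,1]$ we have $\xi^2(\xi^2-\frac23)^2\le\frac19$, and on $[\frac12,1]$ we have $\cos\ell\xi\le\cos\frac{15}8<-0.29$. Hence $m<0$ on $[\frac12,1]$. A primitive of $\xi^2(\xi^2-\frac23)^2$ is $F(\xi)=\frac17\xi^7-\frac4{15}\xi^5+\frac4{27}\xi^3$, and
$$
F(\tfrac12)=0.01130\ldots,\qquad F(1)-F(\tfrac23)=0.00719\ldots,\qquad \sin\tfrac52-\sin\tfrac{15}4=1.17003\ldots
$$
Therefore
\begin{align*}
\int_0^1m^+&\le\tfrac4{15}+\tfrac{11}5F(\tfrac12)=0.2915\ldots,\\
\int_{2/3}^1|m|&=\tfrac4{15}\bigl(\sin\tfrac52-\sin\tfrac{15}4\bigr)-\tfrac{11}5\bigl(F(1)-F(\tfrac23)\bigr)=0.2961\ldots\qedhere
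\end{align*}
\end{proof}

We now fix several auxiliary functions. By (\ref{num}) there is $v\in C_c^\infty(\frac23,1)$ with $0\le v\le1$ and $\int|m|v>0.296$. Take an even $\rho_1\in C_c^\infty(-1,1)$ with $\rho_1\ge0$ and $\int\rho_1^2=1$, and put
$$
\rho(y)=Y^{-1/2}\rho_1(y/Y),\qquad r=\widehat\rho .
$$
The function $r$ is real, and $r^2$ is a rapidly decreasing approximate identity as $Y\to\infty$. So we can fix an absolute constant $Y\ge1$ for which
\begin{equation}\label{Y}
\begin{split}
\int_\bbR m^+(\xi)\int_{-1}^1r^2(\xi-\eta)\,d\eta\,d\xi&<0.584,\\
2\int_{2/3}^1|m(\xi)|\int_\bbR r^2(\xi-\eta)v(\eta)\,d\eta\,d\xi&>0.592 .
\end{split}
\end{equation}
Fix also a real $f\in C_c^\infty(-1,1)$ with $f(0)=1$, and a non-negative $w\in C_c^\infty(\frac14,\frac34)$ with $\int w=1$.

From now on (\ref{range}) is assumed, with $\varepsilon\le1/50$, which is no restriction. We write $\chi_\psi=\chi\psi$, and $Z$, $\vartheta$ refer to this character. For a function $F$ of $\psi$ and $t$ put
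$$
\av{F}=\frac1{\varphi(d)H}\sum_{\psi\bmod d}\int F(\psi,t)\,w\Bigl(\frac{t-T}H\Bigr)dt .
$$
Let $\theta\le\varepsilon/10$ be a small positive number, and let
$$
\lambda=\frac12\log\frac Q{2\pi},\qquad X=e^{\theta\lambda},\qquad \beta(\nu)=\mu(\nu)f\Bigl(\frac{\log\nu}{\log X}\Bigr),\qquad M(t)=\sum_\nu\frac{\beta(\nu)\chi_\psi(\nu)}{\nu^{1/2+it}} .
$$
The Selberg sums attached to the mollifier $M$ are
$$
S(z_1,z_2)=\sum_{(\nu_1\nu_2,q)=1}\frac{\beta(\nu_1)\beta(\nu_2)}{[\nu_1,\nu_2]}\Bigl(\frac{\nu_1}{(\nu_1,\nu_2)}\Bigr)^{z_1}\Bigl(\frac{\nu_2}{(\nu_1,\nu_2)}\Bigr)^{z_2},
$$
and we put $\sigma^2=\lambda S(0,0)\varphi(q)/q$. Define
$$
U(y)=M(t)e^{-i\vartheta(t)}Z(t+y/\lambda),\qquad W(\xi)=\widehat{U\rho}\,(\xi).
$$
For $\frac23\le\xi\le1$ we compare $W(\xi)$ with the short Dirichlet polynomial
$$
A(\xi)=M(t)\sum_n\frac{\chi_\psi(n)}{n^{1/2+it}}V_\xi\Bigl(1-\frac{\log n}\lambda\Bigr),\qquad V_\xi(\eta)=r(\xi-\eta)v(\eta).
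$$

\begin{theorem}\label{th2}
If $\theta$ is sufficiently small and $Q\ge Q_0(\varepsilon,\theta)$, then $\sigma^2>0$ and

\medskip
a) $\displaystyle\av{|W(\xi)|^2}=\sigma^2\Bigl(\int_{-1}^1r^2(\xi-\eta)\,d\eta+O\bigl(\theta(1+|\xi|)^{-8}\bigr)\Bigr)$ for $\xi\in\bbR$;

\medskip
b) $\displaystyle\av{2\Real W(\xi)\overline{A(\xi)}-|A(\xi)|^2}\ge\sigma^2\Bigl(\int r^2(\xi-\eta)v(\eta)\,d\eta+O(\theta)\Bigr)$ for $\frac23\le\xi\le1$;

\medskip
c) $\av{|A(\xi)|^4}\ll_\theta\sigma^4$ for $\frac23\le\xi\le1$.

\medskip\noindent
The implied constants in a) and b) are absolute.
\end{theorem}

Let us deduce Theorem~\ref{th}. Denote by $E_1$ the set of pairs $(\psi,t)$ for which $Z$ has a simple zero in $[t-Y/\lambda,t+Y/\lambda]$, and by $E_2$ its complement. On $E_2$ every sign change of $Z$ in this interval occurs at a zero of order at least three. Hence Lemma~\ref{l1} applies to $g(y)=Z(t+y/\lambda)\rho(y)$. Since $|W(\xi)|=|M(t)||\widehat g(\xi)|$ is even in $\xi$,
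$$
2\int_{2/3}^1|m(\xi)||W(\xi)|^2d\xi\le\int_\bbR m^+(\xi)|W(\xi)|^2d\xi\qquad\text{on }E_2 .
$$
Put $B(\xi)=2\Real W(\xi)\overline{A(\xi)}-|A(\xi)|^2$, so that $B(\xi)\le|W(\xi)|^2$. By a), b) and (\ref{Y}),
\begin{align*}
2\int_{2/3}^1|m(\xi)|\av{B(\xi)1_{E_2}}d\xi&\le\sigma^2(0.584+O(\theta)),\\
2\int_{2/3}^1|m(\xi)|\av{B(\xi)}d\xi&\ge\sigma^2(0.592+O(\theta)).
\end{align*}
Fix $\theta=\theta(\varepsilon)$ small enough. Subtracting, we find $\xi\in[\frac23,1]$ with $\av{B(\xi)1_{E_1}}\gg\sigma^2$. On the other hand, H\"older's inequality with a) and c) gives
$$
\av{B(\xi)1_{E_1}}\le2\av{|W(\xi)|^2}^{1/2}\av{|A(\xi)|^4}^{1/4}\av{1_{E_1}}^{1/4}\ll_\varepsilon\sigma^2\av{1_{E_1}}^{1/4}.
$$
Thus $\av{1_{E_1}}\gg_\varepsilon1$. Each simple zero accounts for a set of $t$ of measure $2Y/\lambda$, so
$$
1\ll_\varepsilon\av{1_{E_1}}\ll\frac1{\varphi(d)H\lambda}\sum_{\psi\bmod d}N^*(T,T+H;\chi_\psi).
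$$
This is Theorem~\ref{th}.

The proof of Theorem~\ref{th2} rests on the following main lemma. We write $\zeta_q(s)=\zeta(s)\prod_{p\mid q}(1-p^{-s})$, $P=qt/2\pi$, and
$$
D_{\alpha_1,\alpha_2}(s)=L(\tfrac12+\alpha_1+s+it,\chi_\psi)\,L(\tfrac12+\alpha_2+s-it,\overline{\chi_\psi}).
$$

\begin{lemma}\label{l2}
Let $|\alpha_1|,|\alpha_2|\le3Y/\lambda$, and suppose that $\alpha=\alpha_1+\alpha_2$ satisfies $|\alpha|\ge1/\lambda$. Let $a,b\le Q^{\varepsilon/20}$ be positive integers with $(a,b)=(ab,q)=1$. Then
\begin{multline*}
\av{D_{\alpha_1,\alpha_2}(0)\chi_\psi(a)\overline{\chi_\psi(b)}(a/b)^{-it}}\\
=\frac{\zeta_q(1+\alpha)}{a^{1/2+\alpha_2}b^{1/2+\alpha_1}}+\av{P^{-\alpha}}\frac{\zeta_q(1-\alpha)}{a^{1/2-\alpha_1}b^{1/2-\alpha_2}}+O_\varepsilon(Q^{-\varepsilon/2}).
\end{multline*}
\end{lemma}

For $d=1$, mean values in this range go back to Motohashi \cite{Mot85}, \cite{Mot88}. Mean squares over cosets were bounded by Heath-Brown \cite{HB78} and evaluated at the central point by Garcia and Young \cite{GY}. We give a proof of the form that we need.

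Two further lemmas are used. The first concerns the diagonal terms.

\begin{lemma}\label{l3}
Let $Q\ge Q_0(\theta)$.

(i) We have $\sigma^2\gg1$.

(ii) Let $|\Real z_1|,|\Real z_2|\le1/(2\log X)$ and $\kappa=(|z_1|+|z_2|)\log X$. Then, with absolute constants,
$$
S(z_1,z_2)=S(0,0)\bigl(1+O(\kappa(1+\kappa)^{O(1)})\bigr).
$$

(iii) Let $\frac23\le\xi\le1$ and write $A(\xi)^2=\sum_{(n,q)=1}c(n)\chi_\psi(n)n^{-1/2-it}$. Then $\sum_{(n,q)=1}c(n)^2/n\ll_\theta1$.
\end{lemma}

The second concerns the complete sums
$$
C(h,k)=\sum_{x\bmod q}\chi(x+h)\overline{\chi(x)}\,e(kx/q),
$$
which arise from the non-diagonal terms. It is a variant of the estimates in \cite{HB78}.

\begin{lemma}\label{l4}
Let $d^2\mid q$, $(c,q)=1$, $K\ge1$ and $\delta>0$. Then
$$
\sum_{\substack{0<|hk|\le K\\ d\mid h}}\frac{|C(h,ck)|}{q^{1/2}|hk|^{1/4}}\ll_\delta(qK)^\delta\Bigl(\Bigl(\frac K{d^2}\Bigr)^{3/4}+\Bigl(\frac q{d^2}\Bigr)^{1/3}\Bigr).
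$$
\end{lemma}

Below, a quantity is called \emph{negligible} if it is $O_{j,\varepsilon}(Q^{-j})$ for every $j$.

\begin{center}
{\bf \S 3. Proof of statements a), b) and c) of Theorem~\ref{th2}}
\end{center}

By Lemma~\ref{l3}(i), any error which tends to zero as $Q\to\infty$ can be included in $O(\theta\sigma^2)$. Stirling's formula gives $\vartheta'(z)=\lambda+O(1)$ for complex $z$ within distance $1$ of $[T,2T]$. Hence $U$ is holomorphic for $|y|\le2Y$, and in this disc
\begin{equation}\label{U}
U(y)=\bigl(1+O(\lambda^{-1})\bigr)e^{iy}M(t)L(\tfrac12+it+iy/\lambda,\chi_\psi).
\end{equation}

\medskip\noindent{\bf Proof of a).}
Suppose first that $|\alpha_1|=2Y/\lambda$ and $|\alpha_2|=3Y/\lambda$. Expand $|M(t)|^2$ and apply Lemma~\ref{l2} with $a=\nu_1/(\nu_1,\nu_2)$ and $b=\nu_2/(\nu_1,\nu_2)$. This gives
\begin{multline*}
\av{|M(t)|^2D_{\alpha_1,\alpha_2}(0)}=\zeta_q(1+\alpha)S(-\alpha_2,-\alpha_1)\\
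+\av{P^{-\alpha}}\zeta_q(1-\alpha)S(\alpha_1,\alpha_2)+O_\varepsilon(XQ^{-\varepsilon/2}).
\end{multline*}
Since $\sum_{p\mid q}(\log p)/p\ll\log\lambda$, we have
$$
\zeta_q(1\pm\alpha)=\pm\frac{\varphi(q)}{q\alpha}\Bigl(1+O\Bigl(\frac{\log\lambda}\lambda\Bigr)\Bigr),\qquad P^{-\alpha}=e^{-2\lambda\alpha}\bigl(1+O(\lambda^{-1})\bigr).
$$
By Lemma~\ref{l3}(ii) both Selberg sums equal $S(0,0)(1+O(\theta))$. Thus
\begin{equation}\label{ms}
\av{|M(t)|^2D_{\alpha_1,\alpha_2}(0)}=\sigma^2\Bigl(\frac{1-e^{-2\lambda\alpha}}{\lambda\alpha}+O(\theta)\Bigr).
\end{equation}
The left side and the main term are holomorphic in $\alpha_1,\alpha_2$. By the maximum principle, (\ref{ms}) holds whenever $|\alpha_1|,|\alpha_2|\le2Y/\lambda$.

Take $\alpha_1=iy_1/\lambda$ and $\alpha_2=-iy_2/\lambda$. The error in (\ref{U}) is estimated by Cauchy's inequality and (\ref{ms}), and we get
$$
\av{U(y_1)\overline{U(\overline{y_2})}}=\sigma^2\Bigl(\int_{-1}^1e^{i\eta(y_1-y_2)}d\eta+\mathcal E(y_1,y_2)\Bigr),
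$$
where $\mathcal E$ is holomorphic and $O(\theta)$ for $|y_1|,|y_2|\le2Y$. Its derivatives of any fixed order are therefore $O(\theta)$ on $[-Y,Y]^2$. Multiply by $(2\pi)^{-1}\rho(y_1)\rho(y_2)e^{-i\xi(y_1-y_2)}$ and integrate over real $y_1,y_2$. In the term containing $\mathcal E$, integrate by parts four times in each variable if $|\xi|>1$. This proves a). \hfill$\square$

\medskip
For b) and c) we need an orthogonality relation. Let $n_1\ne n_2$ and $\min(n_1,n_2)\le Q^{1/3+\varepsilon/2}$. Then
\begin{equation}\label{orth}
\av{\chi_\psi(n_1)\overline{\chi_\psi(n_2)}(n_1/n_2)^{-it}}\quad\text{is negligible.}
\end{equation}
Indeed, the sum over $\psi$ vanishes unless $d\mid n_1-n_2$. In that case
$$
H|\log(n_1/n_2)|\gg\min\bigl(H,\,dH/\min(n_1,n_2)\bigr)\ge Q^{\varepsilon/2},
$$
and we integrate by parts in $t$.

\medskip\noindent{\bf Proof of b).}
Let $y\in[-Y,Y]$, and let $V$ be either $V_\xi$ or the function $\eta\mapsto e^{i\eta y}$. With $a,b$ as in the proof of a), put
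$$
\Sigma(V)=\sum_{(\nu_1\nu_2,q)=1}\frac{\beta(\nu_1)\beta(\nu_2)}{[\nu_1,\nu_2]}\sum_{(l,q)=1}\frac1l\,V\Bigl(1-\frac{\log bl}\lambda\Bigr)V_\xi\Bigl(1-\frac{\log al}\lambda\Bigr).
$$
The polynomial $A(\xi)$ has length at most $XQ^{1/6}$, and the solutions of $\nu_1n_1=\nu_2n_2$ are $n_1=bl$, $n_2=al$. So (\ref{orth}) gives $\av{|A(\xi)|^2}=\Sigma(V_\xi)+O(Q^{-1})$. Next, by Mellin inversion and the convexity bound,
$$
L(\tfrac12+it+iy/\lambda,\chi_\psi)=\sum_n\frac{\chi_\psi(n)e^{-n/Q^{10}}}{n^{1/2+it+iy/\lambda}}+O(Q^{-3}).
$$
Using (\ref{orth}) again, we obtain
$$
\av{e^{iy}M(t)L(\tfrac12+it+iy/\lambda,\chi_\psi)\overline{A(\xi)}}=\Sigma(e^{i\eta y})+O(Q^{-1}).
$$

It remains to evaluate $\Sigma(V)$. There is an absolute $x_0>0$ such that $v(\eta)=0$ for $\eta\ge1-2x_0$. If $\theta\le x_0$, only $l\ge e^{x_0\lambda}$ occur in the inner sum. The number of $l\le x$ prime to $q$ is $x\varphi(q)/q+O(\tau(q))$. By partial summation the inner sum equals
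$$
\lambda\frac{\varphi(q)}q\,\mathcal K\Bigl(\frac{\log(a/b)}\lambda\Bigr)+O\bigl(\tau(q)e^{-x_0\lambda}\bigr),\qquad \mathcal K(u)=\int V(\eta+u)V_\xi(\eta)\,d\eta .
$$
The errors contribute $o(1)$, since $\sum_{\nu_1,\nu_2\le X}1/[\nu_1,\nu_2]\ll\lambda^3$. For both choices of $V$ we have $\mathcal K(u)=\int e^{ixu}\,d\varpi(x)$, where $\varpi$ has a Schwartz density or is concentrated at $x=y$. Each moment of $|\varpi|$ is bounded uniformly in $\xi$ and $y$. Hence Lemma~\ref{l3}(ii) gives
$$
\Sigma(V)=\lambda\frac{\varphi(q)}q\int S\Bigl(\frac{ix}\lambda,-\frac{ix}\lambda\Bigr)d\varpi(x)+o(1)=\sigma^2\bigl(\mathcal K(0)+O(\theta)\bigr).
$$
Treat the error in (\ref{U}) by Cauchy's inequality, and integrate over $y$ against $(2\pi)^{-1/2}\rho(y)e^{-i\xi y}$. We arrive at
\begin{align*}
\av{W(\xi)\overline{A(\xi)}}&=\sigma^2\Bigl(\int r^2(\xi-\eta)v(\eta)\,d\eta+O(\theta)\Bigr),\\
\av{|A(\xi)|^2}&=\sigma^2\Bigl(\int r^2(\xi-\eta)v^2(\eta)\,d\eta+O(\theta)\Bigr).
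\end{align*}
Since $2v-v^2\ge v$, statement b) follows. \hfill$\square$

\medskip\noindent{\bf Proof of c).}
The coefficients $c(n)$ of $A(\xi)^2$ are real and vanish for $n>X^2Q^{1/3}$. Also $X^2Q^{1/3}\le Q^{1/3+\varepsilon/2}$. By (\ref{orth}) and Lemma~\ref{l3}(i), (iii),
$$
\av{|A(\xi)|^4}=\sum_{(n,q)=1}\frac{c(n)^2}n+O(Q^{-1})\ll_\theta1\ll\sigma^4 .
$$
\hfill$\square$

\begin{center}
{\bf \S 4. Proof of the main Lemma~\ref{l2}}
\end{center}

We start from an approximate functional equation of the kind used by Young \cite{You}. It is arranged so that the weights do not depend on the parity of $\chi_\psi$. Put $s_1=\frac12+\alpha_1-s+it$ and $s_2=\frac12+\alpha_2-s-it$. By (\ref{fe}),
\begin{multline*}
D_{\alpha_1,\alpha_2}(-s)=D_{-\alpha_2,-\alpha_1}(s)\,\frac1\pi\Bigl(\frac q{2\pi}\Bigr)^{2s-\alpha}\Gamma(1-s_1)\Gamma(1-s_2)\\
\times\Bigl(\cos\frac{\pi(s_1-s_2)}2-\chi_\psi(-1)\cos\frac{\pi(s_1+s_2)}2\Bigr).
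\end{multline*}
Define $\gamma(s,t)$ by
$$
\frac1\pi\Gamma(1-s_1)\Gamma(1-s_2)\cos\frac{\pi(s_1-s_2)}2=t^{2s-\alpha}\gamma(s,t).
$$
This function is holomorphic for $\Real s\ge-\frac14$. In any fixed vertical strip of this half-plane,
\begin{equation}\label{stir}
\gamma(0,t)=1+O(t^{-1}),\qquad t^j\partial_t^j\gamma(s,t)\ll_j(1+|s|)^{O_j(1)} .
\end{equation}
This follows from Stirling's formula and Cauchy's estimate in $t$, on a disc of radius $t/2$ if $|s|\le\sqrt t$, and of radius $1/10$ otherwise.

Let $G(s)=e^{s^2}(1-4s^2/\alpha^2)$. Move the integral of $D_{\alpha_1,\alpha_2}(s)P^sG(s)/s$ from $\Real s=1$ to $\Real s=-1$, replace $s$ by $-s$ there, and use the functional equation above. The term with $\chi_\psi(-1)$ is negligible, because it carries the factor $\exp(-\pi(t-|\Image s|)^+-|\Image s|^2)$ and $t\ge Q^\varepsilon$. So are the residues at the poles of $\zeta$ when $q=1$. Up to a negligible error,
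\begin{equation}\label{afe}
D_{\alpha_1,\alpha_2}(0)=\sum_{m,n}\frac{\chi_\psi(m)\overline{\chi_\psi(n)}}{\sqrt{mn}}\Bigl(\frac mn\Bigr)^{-it}\Bigl(\frac{\mathcal V_1(mn,t)}{m^{\alpha_1}n^{\alpha_2}}+P^{-\alpha}m^{\alpha_2}n^{\alpha_1}\mathcal V_2(mn,t)\Bigr).
\end{equation}
Here
$$
\mathcal V_1(x,t)=\frac1{2\pi i}\int_{(1)}\Bigl(\frac Px\Bigr)^sG(s)\frac{ds}s,
$$
and $\mathcal V_2$ has the extra factor $\gamma(s,t)$ in the integrand. Shifting the contour, we see that for all $j_1,j_2,j_3\ge0$
\begin{equation}\label{Vb}
x^{j_1}t^{j_2}\partial_x^{j_1}\partial_t^{j_2}\mathcal V_{1,2}(x,t)\ll\lambda^2(1+x/Q)^{-j_3}.
\end{equation}
Multiply (\ref{afe}) by $\chi_\psi(a)\overline{\chi_\psi(b)}(a/b)^{-it}$ and average. The sum over $\psi$ leaves the terms in which $h=am-bn$ is divisible by $d$.

\medskip\noindent{\it The diagonal terms.}
If $h=0$, then $m=bl$ and $n=al$ with $(l,q)=1$. The terms containing $\mathcal V_1$ give the average of
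$$
\frac1{a^{1/2+\alpha_2}b^{1/2+\alpha_1}}\,\frac1{2\pi i}\int_{(1)}\Bigl(\frac P{ab}\Bigr)^s\zeta_q(1+\alpha+2s)G(s)\frac{ds}s .
$$
Move the contour to $\Real s=-\frac14$. The pole of $\zeta_q$ is cancelled by a zero of $G$. The residue at $s=0$ is the first main term of the lemma, and the new integral contributes $O(Q^{-1/5})$. In the same way the terms containing $\mathcal V_2$ give the second main term, with an additional error $O(\lambda/T)$ from (\ref{stir}).

\medskip\noindent{\it The non-diagonal terms.}
Put $\delta=\varepsilon/20$ and $x=bn$, so that $am=x+h$. Insert a smooth partition of unity which localizes $x$ to intervals $[N,2N]$. The terms with $|h|>NQ^\delta/H$ have $H|\log(am/bn)|\gg Q^\delta$. Their sum is negligible by (\ref{Vb}) and integration by parts in $t$. In the other terms $mn\asymp N^2/ab$, so those with $N>Q^{1/2+2\delta}$ are negligible by (\ref{Vb}). There remain $O(\lambda)$ values of $N$, and
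\begin{equation}\label{Nh}
N\le Q^{1/2+2\delta},\qquad 0<|h|\le NQ^\delta/H\le N/4,\qquad d\mid h .
\end{equation}

Fix $N$, $h$ and $t$. The conditions $b\mid x$ and $a\mid x+h$ determine one class $x_1$ modulo $ab$, and the sum over $x$ is
$$
\sum_{x\equiv x_1\,(ab)}\chi(x+h)\overline{\chi(x)}\,\Phi(x)e^{-it\log(1+h/x)} .
$$
Here $\Phi$ is supported in $[N,2N]$ and $\Phi^{(j)}\ll_jQ^{2\delta}N^{-1-j}$. By Poisson summation modulo $abq$, the absolute value of this sum is at most
\begin{equation}\label{poi}
\frac1{abq}\sum_k|C(h,ck)||J(h,k)|,\qquad J(h,k)=\int\Phi(x)e^{-it\log(1+h/x)}e\Bigl(-\frac{kx}{abq}\Bigr)dx,
\end{equation}
where $abc\equiv1\pmod q$. Put
$$
R=\frac{T|h|}N,\qquad R'=\frac{|k|N}{abq}.
$$
For each $j\ge1$, the $j$-th derivative of $t\log(1+h/x)$ has absolute value $\asymp_jRN^{-j}$ on $[N,2N]$. The second derivative test gives
\begin{equation}\label{J}
J(h,k)\ll Q^{2\delta}(1+R)^{-1/2}.
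\end{equation}
Integration by parts gives $J(h,0)\ll Q^{2\delta}(1+R)^{-2}$. It also gives $J(h,k)\ll_jQ^{2\delta}R'^{-j}$ when $R'>Q^\delta(1+R)$, so these values of $k$ contribute negligibly.

Consider $k=0$. Since $\chi$ is primitive, its expansion in additive characters shows that $C(h,0)$ is Ramanujan's sum. Thus $|C(h,0)|\le(h,q)$, and the total contribution is
$$
\ll\sum_N\frac{Q^{2\delta}}q\sum_{h\ne0}\frac{(h,q)}{(1+T|h|/N)^2}\ll\sum_N\frac{Q^{2\delta}\tau(q)N}{qT}\ll Q^{-1/2+5\delta}.
$$

Finally let $k\ne0$ and $R'\le Q^\delta(1+R)$. Then
$$
\frac{T|hk|}{abq}=RR'\le Q^\delta(1+R)^2 .
$$
By (\ref{J}), this implies $J(h,k)\ll Q^{2\delta}(Q^\delta abq/T|hk|)^{1/4}$. By (\ref{Nh}) and $H\le T$ we have $1+R\le2TQ^\delta/H$, so it also implies
$$
|hk|\le K=4Q^{1+5\delta}H^{-2}.
$$
If $K<1$ there are no such terms. Otherwise (\ref{poi}) and Lemma~\ref{l4} bound their contribution by
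$$
\ll Q^{3\delta-1/4}\sum_{\substack{0<|hk|\le K\\ d\mid h}}\frac{|C(h,ck)|}{q^{1/2}|hk|^{1/4}}\ll Q^{10\delta}\Bigl(\frac{Q^{1/2}}{(dH)^{3/2}}+\frac{(q/d^2)^{1/3}}{Q^{1/4}}\Bigr).
$$
By (\ref{range}), $q/d^2\le Q/(dH)\le Q^{2/3}$. The last expression is therefore
$$
\ll Q^{\varepsilon/2}\bigl(Q^{-3\varepsilon/2}+Q^{-1/36}\bigr)\ll Q^{-\varepsilon/2}.
$$
This completes the proof. \hfill$\square$

\begin{center}
{\bf \S 5. Proof of Lemma~\ref{l3}: the Selberg sums}
\end{center}

For (i) we use Selberg's diagonalization. Put $y_l=\sum_{l\mid\nu,\,(\nu,q)=1}\beta(\nu)/\nu$. Then $S(0,0)=\sum_l\varphi(l)y_l^2$ and $\sum_l\mu(l)y_l=\beta(1)=1$. By Cauchy's inequality,
\begin{equation}\label{low}
S(0,0)\ge\Bigl(\sum_{l\le X,\,(l,q)=1}\frac{\mu^2(l)}{\varphi(l)}\Bigr)^{-1}\ge\prod_{p\le X,\ p\nmid q}\Bigl(1-\frac1p\Bigr).
\end{equation}
The number $q$ has $O(1/\theta)$ prime factors larger than $X$. Hence $\sigma^2\gg\lambda/\log X\ge1$.

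For (ii) and (iii) we pass to Euler products by Fourier inversion, as in \cite[Appendix D]{GT}. For $F\in C_c^\infty(\bbR)$ there is a Schwartz function $g_F$ such that
\begin{equation}\label{four}
F\Bigl(\frac{\log n}{\log X}\Bigr)=\int g_F(x)\,n^{-u}dx,\qquad u=\frac{2+ix}{\log X}.
\end{equation}
The resulting products are estimated as follows. Let $k\in\{0,1\}$ and $R\ge2$, and suppose that
\begin{equation}\label{Ep}
E_p=\begin{cases}1-\dfrac kp+O\Bigl(\dfrac1p\min\Bigl(1,\dfrac{R\log p}{\log X}\Bigr)+\dfrac1{p^2}\Bigr),&p\le X,\\[3mm]
1+O\bigl(p^{-1-1/\log X}\bigr),&p>X.\end{cases}
\end{equation}
By Mertens' estimates, the sum of the error terms over all $p$ is $O(\log R)$. Therefore
\begin{equation}\label{prod}
\prod_{p\nmid q}|E_p|\ll R^{O(1)}\prod_{p\le X,\ p\nmid q}\Bigl(1-\frac1p\Bigr)^k .
\end{equation}

Let $|\Real z_1|,|\Real z_2|\le1/\log X$. Inserting (\ref{four}) in the definition of $S$, we get
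$$
S(z_1,z_2)=\iint g_f(x_1)g_f(x_2)\prod_{p\nmid q}\Bigl(1-\frac{p^{z_1-u_1}+p^{z_2-u_2}-p^{-u_1-u_2}}p\Bigr)dx_1dx_2 .
$$
The factors satisfy (\ref{Ep}) with $k=1$ and $R=2+\kappa+|x_1|+|x_2|$. By (\ref{prod}) and (\ref{low}),
$$
S(z_1,z_2)\ll(1+\kappa)^{O(1)}S(0,0).
$$
In the strips $|\Real z_j|\le1/(2\log X)$, Cauchy's estimate bounds the first derivatives of $S$ by $O((1+\kappa)^{O(1)}S(0,0)\log X)$. Integration along the segment from $(0,0)$ to $(z_1,z_2)$ proves (ii).

For (iii), note that $V_\xi(1-\log n/\lambda)=F(\log n/\log X)$ with $F(x)=V_\xi(1-\theta x)$. The Schwartz seminorms of $g_F$ are bounded in terms of $\theta$, uniformly in $\xi$. Apply (\ref{four}) to the eight smooth factors in $c(n)^2$. The sum becomes an integral over $x_1,\dots,x_8$, against a rapidly decreasing function, of the absolutely convergent product $\prod_{p\nmid q}E_p$, where $E_p=\sum_{j\ge0}b_jb_j'p^{-j}$. Here
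$$
\sum_{j\ge0}b_jz^j=\frac{(1-p^{-u_1}z)(1-p^{-u_2}z)}{(1-p^{-u_3}z)(1-p^{-u_4}z)},
$$
and $b_j'$ is defined in the same way with $u_5,\dots,u_8$. We have $b_j,b_j'\ll j+1$ and $b_1=p^{-u_3}+p^{-u_4}-p^{-u_1}-p^{-u_2}$. So (\ref{Ep}) holds with $k=0$ and $R=2+\sum|x_j|$, and (iii) follows from (\ref{prod}). \hfill$\square$

\begin{center}
{\bf \S 6. Proof of Lemma~\ref{l4}: the character sums}
\end{center}

Suppose first that $q=p^n$. If $n\ge2$, the map $z\mapsto\chi(1+z)$ is additive on the multiples of $p^{\lceil n/2\rceil}$. As $\chi$ is primitive, there is $\ell$ prime to $p$ such that
\begin{equation}\label{ell}
\chi(1+z)=e(\ell z/p^n)\qquad\text{whenever } p^{\lceil n/2\rceil}\mid z .
\end{equation}
If $n=1$, put $\ell=1$. Let
$$
p^j=(h,k,p^n),\quad h=p^jh_1,\quad k=p^jk_1,\quad n_1=n-j,\quad \Delta=hk+4\ell .
$$
We shall prove that, with an absolute implied constant,
\begin{equation}\label{loc}
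C(h,k)\ll p^{(n+j)/2}\min\bigl((\Delta,p^n),\,p^{n/3}\bigr),
\end{equation}
and that
\begin{equation}\label{van}
C(h,k)=0\qquad\text{if } n_1\ge2 \text{ and } p\mid h_1k_1 .
\end{equation}

If $n_1=0$, then (\ref{loc}) is trivial. Otherwise $p\nmid(h_1,k_1)$ and $C(h,k)=p^jC'$, where
$$
C'=\sum_{\substack{x\bmod p^{n_1}\\ p\nmid x(x+h)}}F(x),\qquad F(x)=\chi(1+h/x)\,e(k_1x/p^{n_1}).
$$
Division by a unit is understood modulo $p^n$. Let $n_1=1$. For $n=1$, $C'$ is a non-trivial mixed character sum modulo $p$. For $n\ge2$ it is a Kloosterman sum modulo $p$, by (\ref{ell}). In both cases Weil's bound \cite{Weil} gives $|C'|\le2\sqrt p$.

Now let $n_1\ge2$, $s=\lfloor n_1/2\rfloor$ and $s'=\lceil n_1/2\rceil$. For $p\mid u$ we have
$$
\frac{F(x+u)}{F(x)}=\chi\Bigl(1-\frac{hu}{(x+u)(x+h)}\Bigr)e\Bigl(\frac{k_1u}{p^{n_1}}\Bigr).
$$
For $u=p^{s'}z$, formula (\ref{ell}) turns the right side into
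$$
e\Bigl(\frac z{p^s}\Bigl(k_1-\frac{\ell h_1}{x(x+h)}\Bigr)\Bigr).
$$
Averaging over $z$, we may restrict $C'$ to the solutions of
\begin{equation}\label{crit}
k_1x(x+h)\equiv\ell h_1\pmod{p^s}.
\end{equation}
There are none with $p\nmid x(x+h)$ if $p\mid h_1k_1$, which proves (\ref{van}). If $p\nmid h_1k_1$, then (\ref{crit}) implies
$$
k_1^2(2x+h)^2\equiv h_1k_1\Delta\pmod{4p^s},
$$
so it has $O((\Delta,p^s)^{1/2})$ solutions modulo $p^s$. Thus
$$
C'\ll p^{n_1/2}\cdot p^{(s'-s)/2}(\Delta,p^s)^{1/2}.
$$
If $p\mid\Delta$, the factor after the dot is at most $(\Delta,p^n)$, and also at most $p^{s'/2}\le p^{n/3}$. If $p\nmid\Delta$, and either $p=2$ or $n_1$ is even, this factor is bounded. In these cases (\ref{loc}) follows.

There remains the case $n_1=2s+1$, $p\nmid2\Delta$. Then (\ref{crit}) has at most two solutions $x$ modulo $p^s$, and $p\nmid2x+h$ for each of them. Such a solution contributes $p^s\sum_{z\bmod p}F_z$ to $C'$, where $F_z=F(x+p^sz)$. From the definition of $F$,
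$$
\frac{F_{z+z'}F_0}{F_zF_{z'}}=\chi\Bigl(1+p^{n-1}zz'\,\frac{h_1(2x+h)}{x^2(x+h)^2}\Bigr)=e\Bigl(\frac{\ell'zz'}p\Bigr),\qquad p\nmid\ell' .
$$
Hence $|\sum_zF_z|^2=\sum_{z'}F_{z'}\overline{F_0}\sum_ze(\ell'zz'/p)=p$, and $|C'|\le2p^{n_1/2}$. This proves (\ref{loc}).

Suppose in addition that $d=p^g>1$, $2g\le n$ and $d\mid h$. If $d\nmid k$, then $n_1\ge2$ and $p\mid h_1$, so $C(h,k)=0$ by (\ref{van}). If $d\mid k$ and $d>2$, then $(\Delta,p^n)\le4$. If $d=2$, then $p^{n/3}\ll(p^n/d^2)^{1/3}$. So for $d\mid h$ we may always replace $p^{n/3}$ in (\ref{loc}) by $(p^n/d^2)^{1/3}$.

For general $q$, the sum $C(h,ck)$ is a product of sums modulo the prime powers exactly dividing $q$. In each factor $k$ is multiplied by a unit independent of $h$ and $k$. By the Chinese remainder theorem there is therefore an integer $\ell$, prime to $q$ and independent of $h,k$, with the following property. If $d\mid h$, then $C(h,ck)=0$ unless $d\mid k$, and
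$$
C(h,ck)\ll_\delta q^{1/2+\delta/2}(h,k,q)^{1/2}\min\bigl((hk+4\ell,q),\,\Omega\bigr),\qquad \Omega=(q/d^2)^{1/3}.
$$
Put $q_1=(h/d,k/d,q)$ and $hk=d^2q_1^2n$. Then $(h,k,q)^{1/2}|hk|^{-1/4}\le|n|^{-1/4}$, and each pair $q_1,n$ arises from at most $2\tau(|n|)$ pairs $h,k$. Writing $q_2=(hk+4\ell,q)$, we bound the sum in the lemma by
$$
\ll_\delta q^{\delta/2}K^\delta\sum_{q_1\mid q}\sum_{q_2\mid q}\min(q_2,\Omega)\sum_{\substack{0<|n|\le K/d^2\\ q_2\mid d^2q_1^2n+4\ell}}|n|^{-1/4}.
$$
Since $(\ell,q)=1$, the inner sum is empty unless $(d^2q_1^2,q_2)\mid4$. In that case $n$ runs over one residue class to a modulus at least $q_2/4$. For given $q_1$ and $q_2$, the two terms nearest to the origin contribute $O(\Omega)$. The others contribute
$$
\ll q_2\sum_{1\le l\le4K/(d^2q_2)}(lq_2)^{-1/4}\ll(K/d^2)^{3/4}.
$$
Summation over $q_1$ and $q_2$ completes the proof of Lemma~\ref{l4}, and with it the proof of Theorem~\ref{th}. \hfill$\square$

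\end{document}
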